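\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\newtheorem{letteredproposition}[letteredtheorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MM}{\mathfrak{M}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{The Maximal Number of Moduli of a Surface of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a minimal complex surface of general type depends on at most $\frac{7}{2}K^{2}+28$ moduli, apart from two families of double planes which have one more.
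  The bound is sharp for every even value of $K^{2}$ other than the two exceptional ones, and it is only reached on the Noether line.
  The proof combines estimates for the global sections of $\Omega_{X}(K_{X})$ with a parameter count for double covers of ruled surfaces.
\end{abstract}

\maketitle

\section{Introduction}
A curve of genus $g\geq 2$ depends on $3g-3=\frac{3}{2}\deg K$ moduli, but there is no such formula for surfaces.
A minimal surface of general type $X$ is expected to have $10\chi-2K^{2}$ moduli.
The actual number is often larger, since the obstruction space $H^{2}(T_{X})$ need not vanish, and it varies among components of the moduli space with the same invariants.
In this article, we consider the classical problem of how large the number of moduli can be.

For arbitrary surfaces the standard answer is Catanese's bound $10\chi+3K^{2}+108$, which drops to $10\chi+q+1$ when there is a smooth irreducible canonical curve~\cite{Cat84}.
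Through Noether's inequality these give $8K^{2}+138$ and $5K^{2}+31$.
On the other hand, Horikawa's surfaces on the Noether line $K^{2}=2\chi-6$ have about $\frac{7}{2}K^{2}$ moduli~\cite{Hor76a}.
To our knowledge, even the optimal coefficient of $K^{2}$ has not been determined.
We find both the coefficient and the constant term:

\begin{letteredtheorem}[\ref{theorem:main}]
  \label{maintheorem}
  Suppose $\MM$ is an irreducible component of the moduli space of complex surfaces of general type, and let $K^{2}$ and $\chi$ be the invariants of the minimal models.
  Then
  \[
    \dim\MM\leq\frac{7}{2}K^{2}+28,
  \]
  with exactly two exceptions: the component of double planes branched along an octic ($K^{2}=2$, dimension $36$) and the component of double planes branched along a curve of degree $10$ ($K^{2}=8$, dimension $57$).
  If equality holds then $K^{2}=2\chi-6$.
\end{letteredtheorem}

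Horikawa's families show that the bound is sharp (Remark \ref{remark:sharp}).
Thus, for even $K^{2}$, the moduli space of all surfaces of general type with that $K^{2}$ has dimension exactly $\frac{7}{2}K^{2}+28$, or one more if $K^{2}=2,8$.

Far from the Noether line the theorem follows from a bound on the whole tangent space $H^{1}(T_{X})$.
This bound holds at every point of the moduli space, reduced or not.

\begin{letteredproposition}[\ref{lemma:tangentSpace}, \ref{proposition:oneForms}]
  \label{mainproposition}
  Every minimal surface of general type satisfies $h^{1}(T_{X})\leq 11\chi+K^{2}+1$.
  If $|2K|$ is base point free, for example if $K^{2}\geq 5$, then
  \[
    h^{1}(T_{X})\leq 10\chi+K^{2}+2.
  \]
  If $|K|$ is base point free then
  \[
    h^{1}(T_{X})\leq 10\chi-K^{2}+q+\max\left\{p_{g}+q,\ \tfrac{1}{2}K^{2}+1\right\}.
  \]
\end{letteredproposition}

\subsection*{Outline}
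Section 2 collects the results we quote and reviews earlier work.
Section 3 proves Proposition \ref{mainproposition} and a version allowing $|K|$ to have a base locus.
Section 4 treats double covers of ruled surfaces, and Section 5 proves Theorem \ref{maintheorem}.

The obstruction space is dual to $H^{0}(\Omega_{X}(K))$.
We bound this space by restricting to bicanonical or canonical curves.
On a curve, the sections of a rank $2$ bundle either lie in a line subbundle or are controlled by the determinant.
A Grauert--M\"ulich argument bounds the degrees of the line subbundles, and Clifford's theorem applies.
This proves the theorem, up to a few small cases, unless the surface is birationally a double cover of a ruled surface.

The extremal surfaces are such double covers, so there we cannot afford any loss.
We contract the quotient to a plane or a geometrically ruled surface on which the branch curve has small multiplicities, and count curves of the same geometric genus as the branch curve.
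The choice of contraction lets us compare the parameters lost at each singularity with the drop in $K^{2}$, without classifying the singularities.

\subsection*{Notation and Assumptions}
We work over $\mathbb{C}$.
Throughout, $X$ is a smooth minimal projective surface of general type with canonical divisor $K$, and $\chi=\chi(\OO_{X})=1-q+p_{g}$.
Numerical equivalence is written $\equiv$.
A ruling is a morphism to a smooth curve with general fiber $\PP^{1}$, and a geometrically ruled surface is a $\PP^{1}$-bundle over a smooth curve.
A very general point of a variety is a point outside a suitable countable union of proper closed subsets.

\section{Generalities on Surfaces of General Type and Their Moduli}
This section contains no new results.
We use the basic theory of surfaces as in \cite{BHPV}; in particular $\chi\geq 1$, $h^{0}(T_{X})=0$, and $h^{0}(mK)=\chi+\binom{m}{2}K^{2}$ for $m\geq 2$.
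Canonical models with fixed $K^{2}$ and $\chi$ have a quasi-projective coarse moduli space~\cite{Gie77}.
We say $X$ belongs to a component of this space if its canonical model does.

\begin{definition}
  The excess of an irreducible component $\MM$ of the moduli space is
  \[
    \eta=\dim\MM-\tfrac{7}{2}K^{2}-28.
  \]
\end{definition}

\begin{lemma}
  \label{lemma:tangentSpace}
  We have $h^{1}(T_{X})=10\chi-2K^{2}+h^{0}(\Omega_{X}(K))$.
  If $X$ belongs to $\MM$ then
  \begin{equation}
    \label{equation:excess}
    \eta\leq h^{0}(\Omega_{X}(K))-\tfrac{11}{2}K^{2}+10\chi-28
    =h^{0}(\Omega_{X}(K))-\tfrac{11}{2}K^{2}+10p_{g}-10q-18.
  \end{equation}
\end{lemma}
\begin{proof}
  The first formula is Riemann--Roch and Serre duality.
  By simultaneous resolution, the Kuranishi space of $X$ maps onto that of its canonical model~\cite{BW74}.
  Hence $\dim\MM\leq h^{1}(T_{X})$.
\end{proof}

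\begin{theorem}
  \label{theorem:quoted}
  The following hold.
  \begin{enumerate}
    \item \cite{Eno88} Every invertible subsheaf $\mathscr{A}\subset\Omega_{X}$ satisfies $K\cdot\mathscr{A}\leq\frac{1}{2}K^{2}$.
    \item \cite{Miy87} If $Y$ is a smooth projective surface that is not uniruled, $\mathscr{A}\subset\Omega_{Y}$ is invertible, and $D$ is nef, then $\mathscr{A}\cdot D\leq K_{Y}\cdot D$.
    \item \cite{Rei88,Fra91} If $K^{2}\geq 5$ or $p_{g}\geq 2$ then $|2K|$ is base point free.
    \item \cite{Ste77} A regular $1$-form on the smooth locus of a surface with quotient singularities extends to any resolution.
    \item \cite{AC81,DS17} Let $V$ be an irreducible locally closed subset of the Hilbert scheme of a smooth projective surface $Y$, parametrizing integral curves of fixed geometric genus.
    If $\phi:\widetilde{\Gamma}\to Y$ is the normalization of a general member then $\dim V\leq h^{0}(K_{\widetilde{\Gamma}}-\phi^{*}K_{Y})$.
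  \end{enumerate}
\end{theorem}

The earlier results on the number of moduli that are closest to ours are these.
\begin{itemize}
  \item Castelnuovo claimed the bound $p_{g}+2q$ for irregular surfaces without irrational pencils~\cite{Cas49}.
  Catanese showed that this fails in general and proved a bound of this kind under further hypotheses~\cite{Cat84}.
  \item The same article proves the two bounds recalled in the introduction.
  \item Horikawa classified the surfaces with $K^{2}=2p_{g}-4$ and $K^{2}=2p_{g}-3$ and counted their moduli~\cite{Hor76a,Hor76b}.
  We only quote one case: if $K^{2}=1$ and $p_{g}=2$ then the canonical model is a hypersurface of degree $10$ in $\PP(1,1,2,5)$, and there are $28$ moduli~\cite{Hor76b}.
\end{itemize}
Like the general bounds, our argument estimates $H^{2}(T_{X})$ by restriction to curves.
Like Horikawa's, it uses the double cover structure near the Noether line.

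\section{Bounding Twisted One-Forms}
In this section we bound $h^{0}(\Omega_{X}(K))$.
We pass from a bundle to its determinant, and we restrict repeatedly to curves, where Clifford's theorem and Riemann--Roch apply.
Rekuski combines the same two devices to bound sections of globally generated sheaves~\cite[Lemma 3.2, Proposition 3.5]{Rek23}.
Our bundle need not be globally generated, so we also have to control its line subbundles.

On a smooth curve of genus $g$, set
\[
  \varphi(m)=\max\left\{\tfrac{m}{2}+1,\ m+1-g\right\}\qquad(m\geq 0).
\]
A line bundle of degree at most $m$ has at most $\varphi(m)$ independent sections, and $\varphi(m)=\frac{m}{2}+1$ when $m\leq 2g-2$.

\begin{lemma}
  \label{lemma:determinant}
  Suppose $\mathscr{E}$ is a rank $2$ bundle on a smooth projective variety.
  Either all global sections of $\mathscr{E}$ lie in one invertible subsheaf, or $h^{0}(\mathscr{E})\leq h^{0}(\det\mathscr{E})+1$.

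  In particular, suppose the variety is a curve and all line subbundles of $\mathscr{E}$ have degree at most $m$, where $m\geq 0$.
  Then $h^{0}(\mathscr{E})\leq\max\{h^{0}(\det\mathscr{E})+1,\varphi(m)\}$.
  If also $\deg\mathscr{E}\leq m$ then $h^{0}(\mathscr{E})\leq\varphi(m)+1$.
\end{lemma}
\begin{proof}
  We may assume $\mathscr{E}$ has a nonzero section.
  Let $\mathscr{A}$ be the saturation of the subsheaf it generates.
  Then $\mathscr{A}$ is invertible and $\mathscr{E}/\mathscr{A}$ embeds in $\mathscr{B}=\det\mathscr{E}\otimes\mathscr{A}^{-1}$, so $h^{0}(\mathscr{E})\leq h^{0}(\mathscr{A})+h^{0}(\mathscr{B})$.
  If some section does not lie in $\mathscr{A}$ then $h^{0}(\mathscr{B})>0$.
  The addition map $|\mathscr{A}|\times|\mathscr{B}|\to|\det\mathscr{E}|$ is finite, so $h^{0}(\mathscr{A})+h^{0}(\mathscr{B})\leq h^{0}(\det\mathscr{E})+1$.
\end{proof}

The next lemma follows the usual proof of the Grauert--M\"ulich theorem~\cite[Section 3.1]{HL10}.

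\begin{lemma}
  \label{lemma:restriction}
  Suppose $\sigma:X'\to X$ is a birational morphism from a smooth projective surface, and $|D|$ is a base point free linear system on $X'$ with $D^{2}>0$.
  For a general member $D$, every line subbundle of $\sigma^{*}\Omega_{X}|_{D}$ has degree at most
  \[
    \max\left\{K_{X'}\cdot D,\ \tfrac{1}{2}(\sigma^{*}K\cdot D+D^{2})\right\}.
  \]
\end{lemma}
\begin{proof}
  Write $\mathscr{E}=\sigma^{*}\Omega_{X}$.
  A general $D$ is smooth and irreducible.
  Assume the largest degree $m$ of a line subbundle of $\mathscr{E}|_{D}$ satisfies $2m>\sigma^{*}K\cdot D+D^{2}$.

  Let $\mathscr{M}$ be the kernel of $H^{0}(D)\otimes\OO_{X'}\to\OO_{X'}(D)$.
  The universal divisor $I\subset X'\times|D|$ is the bundle of lines in $\mathscr{M}$; let $p:I\to X'$ be the projection.
  Over an open subset of $|D|$, the relative Harder--Narasimhan filtration gives a line subbundle $\mathscr{N}\subset p^{*}\mathscr{E}$ of degree $m$ on each member.
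  Differentiating along the fibers of $p$ gives a morphism
  \[
    \theta:T_{I/X'}\to\mathscr{N}^{-1}\otimes(p^{*}\mathscr{E}/\mathscr{N}).
  \]
  By the Euler sequence $T_{I/X'}|_{D}$ is a quotient of $\mathscr{M}|_{D}$, and by the Koszul complex $\mathscr{M}$ is a quotient of a direct sum of copies of $\OO_{X'}(-D)$.
  The target of $\theta$ has degree $\sigma^{*}K\cdot D-2m<-D^{2}$ on $D$.
  Hence $\theta=0$.

  The fibers of $p$ are irreducible, so $\mathscr{N}$ generically agrees with the pullback of a saturated invertible subsheaf $\mathscr{A}\subset\mathscr{E}$.
  A general $D$ avoids the finitely many points where $\mathscr{A}$ is not a subbundle, so $m=\mathscr{A}\cdot D$.
  Since $\mathscr{E}\subset\Omega_{X'}$, Theorem \ref{theorem:quoted}(2) gives $m\leq K_{X'}\cdot D$.
\end{proof}

\begin{proposition}
  \label{proposition:oneForms}
  Suppose $X$ is a minimal surface of general type.
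  \begin{enumerate}
    \item We have $h^{0}(\Omega_{X}(K))\leq 3K^{2}+\chi+1$.
    \item If $|2K|$ is base point free then $h^{0}(\Omega_{X}(K))\leq 3K^{2}+2$.
    \item If $|K|$ is base point free then $h^{0}(\Omega_{X}(K))\leq K^{2}+q+\max\{p_{g}+q,\frac{1}{2}K^{2}+1\}$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  (1) The determinant $\OO_{X}(3K)$ has $3K^{2}+\chi$ sections.
  By Lemma \ref{lemma:determinant} we may therefore assume all sections lie in an invertible subsheaf $\mathscr{A}$ with $h^{0}(\mathscr{A})\geq 2$.
  By Theorem \ref{theorem:quoted}(1), the moving part $P$ of $|\mathscr{A}|$ has $K\cdot P\leq\frac{3}{2}K^{2}$.
  If $|P|$ is composed with a pencil then $h^{0}(\mathscr{A})\leq K\cdot P+1$, because $K$ has positive degree on the curves of the pencil.
  Otherwise $|P|$ maps $X$ onto a nondegenerate surface, and $h^{0}(\mathscr{A})\leq P^{2}+2\leq\frac{9}{4}K^{2}+2$ by the Hodge index theorem.
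  Both bounds are at most $3K^{2}+\chi+1$.

  (2) A general $D\in|2K|$ has genus $3K^{2}+1$.
  Since $\Omega_{X}(-K)\cong T_{X}$ has no sections, $H^{0}(\Omega_{X}(K))$ injects into $H^{0}(\Omega_{X}(K)|_{D})$.
  The restricted bundle has determinant $K_{D}$, and its line subbundles have degree at most $5K^{2}$ by Lemma \ref{lemma:restriction}.
  Lemma \ref{lemma:determinant} gives the bound $\max\{3K^{2}+2,\frac{5}{2}K^{2}+1\}$.

  (3) A general $D\in|K|$ has genus $K^{2}+1$.
  The bundle $\Omega_{X}(K)|_{D}$ has Euler characteristic $K^{2}$ and Serre dual $\Omega_{X}|_{D}$.
  Therefore
  \[
    h^{0}(\Omega_{X}(K))\leq q+K^{2}+h^{0}(\Omega_{X}|_{D}).
  \]
  Line subbundles of $\Omega_{X}|_{D}$ have degree at most $K^{2}$ by Lemma \ref{lemma:restriction}, and $h^{0}(K|_{D})\leq p_{g}-1+q$.
  Now apply Lemma \ref{lemma:determinant}.
\end{proof}

We next allow a base locus.

\begin{definition}
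  \label{definition:canonicalSystem}
  Suppose the canonical map is generically finite.
  Let $\sigma:X'\to X$ be the minimal sequence of blow-ups resolving the base points of the moving part of $|K|$.
  Write $\sigma^{*}|K|=|D|+Z$ with $|D|$ base point free, and set
  \[
    a=\sigma^{*}K\cdot D,\qquad b=D^{2},\qquad u=a-b=Z\cdot D,\qquad\varepsilon=(K_{X'}-\sigma^{*}K)\cdot D.
  \]
\end{definition}

If $m_{i}\geq 1$ are the multiplicities of the base points then $\varepsilon=\sum m_{i}\leq\sum m_{i}^{2}\leq u$.
By adjunction and the Hodge index theorem, with $g$ the genus of a general $D$,
\begin{equation}
  \label{equation:canonicalSystem}
  2g-2=2b+u+\varepsilon,\qquad a\leq K^{2},\qquad a^{2}\geq bK^{2}.
\end{equation}
If $u=0$ then $a=b=K^{2}$, so $\sigma^{*}K\cdot Z=Z^{2}=0$.
In that case $Z=0$ and $|K|$ is base point free.

\begin{proposition}
  \label{proposition:baseLocus}
  Use the notation of Definition \ref{definition:canonicalSystem}.
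  \begin{enumerate}
    \item If $a=K^{2}$ then $h^{0}(\Omega_{X}(K))\leq\frac{3}{2}b+2u+2+q$.
    \item If $a>\frac{3}{4}K^{2}$ then $h^{0}(\Omega_{X}(K))\leq 2b+\frac{9}{2}u+4$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Write $\mathscr{E}=\sigma^{*}\Omega_{X}$ and take $D$ general.
  Then
  \[
    h^{0}(\Omega_{X}(K))\leq h^{0}(\mathscr{E}(\sigma^{*}K)|_{D})+h^{0}(\mathscr{E}(Z)).
  \]
  The bundle $\mathscr{E}|_{D}$ has degree $a$, and its line subbundles have degree at most $a+\varepsilon$ by Lemma \ref{lemma:restriction}.

  The Euler characteristic of $\mathscr{E}(\sigma^{*}K)|_{D}$ is $3a-(2g-2)=b+2u-\varepsilon$.
  Its Serre dual is the twist of $\mathscr{E}|_{D}$ by $K_{D}-2\sigma^{*}K|_{D}$, a divisor of degree $\varepsilon-u$.
  Thus the Serre dual and all its line subbundles have degree at most $b+2\varepsilon$, which is at most $2g-2$.
  By Lemma \ref{lemma:determinant},
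  \begin{equation}
    \label{equation:firstSlice}
    h^{0}(\mathscr{E}(\sigma^{*}K)|_{D})\leq(b+2u-\varepsilon)+\left(\tfrac{1}{2}b+\varepsilon+2\right)=\tfrac{3}{2}b+2u+2.
  \end{equation}

  If $a=K^{2}$ then $\sigma^{*}K\cdot Z=0$, so $Z$ is contracted in the canonical model.
  The canonical model has quotient singularities, so $h^{0}(\mathscr{E}(Z))\leq q$ by Theorem \ref{theorem:quoted}(4).
  This proves (1).

  For (2) we restrict once more.
  A nonzero section of $\mathscr{E}(Z-D)$ would embed $\OO_{X}(\sigma_{*}(D-Z))$ in $\Omega_{X}$.
  This sheaf has degree $2a-K^{2}>\frac{1}{2}K^{2}$ against $K$, so there is no such section by Theorem \ref{theorem:quoted}(1).
  The bundle $\mathscr{E}(Z)|_{D}$ and all its line subbundles have degree at most $b+3u$.
  Hence
  \[
    h^{0}(\mathscr{E}(Z))\leq\varphi(b+3u)+1\leq\tfrac{1}{2}b+\tfrac{5}{2}u+2,
  \]
  and we add this to \eqref{equation:firstSlice}.
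\end{proof}

\section{Counting Double Covers of Ruled Surfaces}
In this section $X$ is a very general member of $\MM$ and $\iota$ is an involution of $X$.
The fixed locus of $\iota$ is the disjoint union of a smooth curve and a finite set.
Let $\tau:\widetilde{X}\to X$ blow up the finite set, and let $\pi:\widetilde{X}\to W$ be the quotient by $\iota$.
Then $W$ is smooth and $\pi$ is branched along a smooth divisor $B+C$.
Here $B$ is the image of the fixed curve, and $C$ is a union of $(-2)$-curves, one for each isolated fixed point.
Set
\[
  N=2K_{W}+B.
\]
By the Hurwitz formula $\pi^{*}N=2\tau^{*}K$.
Thus $N$ is nef, $N^{2}=2K^{2}$, and $N\cdot C=0$.
This setup is standard in the study of involutions; see for instance \cite{CCM07}.

\begin{definition}
  Suppose $\psi:W\to W_{0}$ is a composition of $\ell$ blow-downs, with total exceptional divisors $e_{1},\ldots,e_{\ell}$.
  Write $K_{0}=K_{W_{0}}$, $N_{0}=\psi_{*}N$, $B_{0}=\psi_{*}B$, and
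  \[
    N=\psi^{*}N_{0}-\sum n_{i}e_{i},\qquad n_{i}=N\cdot e_{i}\geq 0.
  \]
  We call $\psi$ a model of index $\mu>0$ if $n_{i}\leq\mu$ for all $i$ and one of the following holds.
  \begin{itemize}
    \item (Ruled model) $W_{0}$ is geometrically ruled with fiber $F$, and $N_{0}\cdot F=2\mu$.
    \item (Plane model) $W_{0}=\PP^{2}$, and $N_{0}$ has degree $3\mu$.
  \end{itemize}
\end{definition}

In a ruled model $N_{0}+\mu K_{0}$ is numerically a multiple of $F$.
We construct models by the minimal model program with scaling, as in Reid's study of surfaces of small degree~\cite{Rei86}.

\begin{lemma}
  \label{lemma:models}
  The following hold.
  \begin{enumerate}
    \item If $W$ has a ruling with fiber $F$ and $N\cdot F=2$ then $W$ has a ruled model of index $1$.
    \item If $\Gamma$ is a nef divisor on $W$ with $K_{W}\cdot\Gamma<0$ then $W$ has a model of index $\mu\leq(N\cdot\Gamma)/(-K_{W}\cdot\Gamma)$ with $N_{0}+\mu K_{0}$ nef.
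  \end{enumerate}
\end{lemma}
\begin{proof}
  The pushforward of a nef divisor under a birational morphism of smooth surfaces is nef.

  (1) Since $K_{W}\cdot F=-2$, the $(-1)$-curves in a reducible fiber have total multiplicity at least $2$.
  One of them therefore has degree at most $1$ against $N$.
  Contract it and repeat.

  (2) The divisor $K_{W}$ is not pseudoeffective, so no smooth surface birational to $W$ has nef canonical class.
  Each $K_{W}$-negative extremal ray is spanned by a $(-1)$-curve, a fiber of a $\PP^{1}$-bundle structure, or a line in $W=\PP^{2}$.
  On these curves $E$ the ratio $(N\cdot E)/(-K_{W}\cdot E)$ lies in $\frac{1}{6}\mathbb{Z}_{\geq 0}$, so it attains a minimum $t$.
  By the cone theorem $N+tK_{W}$ is nef.
  If a $(-1)$-curve attains the minimum, contract it and repeat.
  The corresponding $n_{i}$ equals $t$, and $t$ does not decrease because $N+tK_{W}$ remains nef after pushforward.

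  The process stops at a geometrically ruled surface or at $\PP^{2}$.
  The last value $\mu$ of $t$ is positive because $N_{0}$ is big, and we obtain a model of index $\mu$.
  Finally,
  \[
    N+\mu K_{W}=\psi^{*}(N_{0}+\mu K_{0})+\sum(\mu-n_{i})e_{i}
  \]
  has nonnegative intersection with $\Gamma$.
\end{proof}

We now count branch curves.
Let $c=q(W)$.

\begin{lemma}
  \label{lemma:count}
  For any model,
  \[
    \dim\MM\leq\frac{B_{0}^{2}-K_{0}\cdot B_{0}}{2}-\chi(T_{W_{0}})-\sum\frac{n_{i}(n_{i}+3)}{2}-\frac{\ell}{3}+\delta,
  \]
  where $\delta=0$ if $c=0$, and $\delta=(2c-1)(2\mu+4)$ if $c\geq 1$.
\end{lemma}
\begin{proof}
  From $B=N-2K_{W}$ we get $B=\psi^{*}B_{0}-\sum(n_{i}+2)e_{i}$.
  Hence the center of each blow-up is a singular point of the image of $B$ at that stage.
  By induction, it is a singular point of the reduced total transform of $B_{0}$.
  This has two consequences.
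  First, the pair $(W_{0},B_{0})$ determines $W$, then $B+C$, and then $X$, up to countably many choices.
  Second, the stabilizer of $B_{0}$ in $G=\operatorname{Aut}^{0}(W_{0})$ is finite.
  Indeed, its identity component lifts to $W$ and preserves $B+C$, so its vector fields lift to $\widetilde{X}$, which has none.

  A geometrically ruled surface has at most one curve of negative self-intersection, and such a curve is a section.
  Let $\Delta$ be the component of $B_{0}$ of negative self-intersection if there is one, and let $\Delta=0$ otherwise.
  Set $\mathscr{T}=T_{W_{0}}(-\log\Delta)$.
  Then $\dim G=h^{0}(\mathscr{T})$.
  Moreover $h^{2}(\mathscr{T})=0$, because $\Omega_{W_{0}}(\log\Delta)(K_{0})$ has no sections on a general fiber or line.

  Surfaces equipped with an involution and a model form countably many algebraic families.
  As $X$ is very general, there is a smooth variety $S$ with a quasi-finite dominant map to $\MM$, carrying a family of such surfaces with the same numerical data as $X$.
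  These data include the classes and geometric genera of the components of $B_{0}$.
  The claimed inequality only involves numerical data, so we may assume $X$ is the fiber over a point $0\in S$.
  Near $0$, the family of pairs $(W_{0},\Delta)$ is induced from the Kuranishi family of the central pair, whose base has dimension at most $h^{1}(\mathscr{T})$~\cite{Kaw78}.
  It is therefore trivial over an analytic germ $S'\subset S$ of dimension at least $\dim\MM-h^{1}(\mathscr{T})$.
  This gives curves $B_{0,s}\subset W_{0}$ for $s\in S'$.
  By the first paragraph, the map $(\gamma,s)\mapsto\gamma(B_{0,s})$ from $G\times S'$ to the Hilbert scheme of $W_{0}$ has countable fibers.
  Thus the curves on $W_{0}$ with the same numerical data as $B_{0}$ form a family of dimension at least
  \[
    \dim\MM-h^{1}(\mathscr{T})+h^{0}(\mathscr{T})=\dim\MM+\chi(T_{W_{0}})-\chi(\OO_{\Delta}(\Delta)).
  \]

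  We bound this dimension one component at a time.
  For a component $\Gamma$ of $B_{0}$ of geometric genus $g_{\Gamma}$, set $r(\Gamma)=g_{\Gamma}-1-K_{0}\cdot\Gamma$.
  If $\Delta\neq 0$ then it does not move, and $r(\Delta)=\chi(\OO_{\Delta}(\Delta))$.
  By Theorem \ref{theorem:quoted}(5) and Riemann--Roch, any other component moves in dimension at most
  \[
    r(\Gamma)+\max\{0,K_{0}\cdot\Gamma+1\}.
  \]
  The last term vanishes on $\PP^{2}$ and for fibers.
  If $\Gamma\neq\Delta$ is horizontal then $\Gamma^{2}\geq 0$, so
  \[
    K_{0}\cdot\Gamma=(2c-2)(\Gamma\cdot F)-\frac{\Gamma^{2}}{\Gamma\cdot F}\leq(2c-2)(\Gamma\cdot F).
  \]
  Since $B_{0}\cdot F=2\mu+4$, the last terms add up to at most $\delta$.
  We conclude
  \[
    \dim\MM\leq\sum_{\Gamma\subset B_{0}}r(\Gamma)-\chi(T_{W_{0}})+\delta.
  \]

  Let $v$ be the number of components of $B$ contracted by $\psi$.
  They are rational, so adjunction on the smooth curve $B$ gives
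  \[
    \sum_{\Gamma\subset B_{0}}r(\Gamma)=\frac{B^{2}+K_{W}\cdot B}{2}+v-K_{0}\cdot B_{0}
    =\frac{B_{0}^{2}-K_{0}\cdot B_{0}}{2}-\sum\frac{n_{i}(n_{i}+3)}{2}-\ell+v.
  \]
  A smooth rational curve on $X$ has self-intersection at most $-2$, so a contracted component of $B$ has self-intersection at most $-4$.
  At least three centers of blow-ups therefore lie on it.
  Each center lies on at most two exceptional curves, so $3v\leq 2\ell$.
  The lemma follows.
\end{proof}

\begin{proposition}
  \label{proposition:doubleCovers}
  If $W$ has a ruled model of index $\mu$ then
  \begin{equation}
    \label{equation:ruled}
    \eta\leq-\frac{5}{2}\left(1-\frac{1}{\mu}\right)(K^{2}-4\mu)-\sum\frac{n_{i}}{4}-\frac{\ell}{3},
  \end{equation}
  and the inequality is strict if $c\geq 1$.
  If $W$ has a plane model with $\deg N_{0}=d$ then
  \begin{equation}
    \label{equation:plane}
    \eta\leq\frac{9}{4}-\frac{5}{4}(d-3)^{2}+\sum\frac{n_{i}(5n_{i}-6)}{4}-\frac{\ell}{3}.
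  \end{equation}
\end{proposition}
\begin{proof}
  We have $B_{0}=N_{0}-2K_{0}$ and $N_{0}^{2}=2K^{2}+\sum n_{i}^{2}$.
  For a ruled model, $(N_{0}+\mu K_{0})^{2}=0$ gives
  \begin{equation}
    \label{equation:degree}
    -K_{0}\cdot N_{0}=\frac{N_{0}^{2}}{2\mu}+\frac{\mu}{2}K_{0}^{2}.
  \end{equation}
  Since $K_{0}^{2}=8(1-c)$ and $\chi(T_{W_{0}})=6(1-c)$, Lemma \ref{lemma:count} becomes
  \[
    \dim\MM\leq K^{2}+\frac{5K^{2}}{2\mu}+(10\mu+18)(1-c)+\delta+\sum\left(\frac{5n_{i}^{2}}{4\mu}-\frac{3n_{i}}{2}\right)-\frac{\ell}{3}.
  \]
  Now \eqref{equation:ruled} follows from $n_{i}\leq\mu$, together with $\delta<(10\mu+18)c$ for $c\geq 1$.

  For a plane model $B_{0}$ has degree $d+6$, and Lemma \ref{lemma:count} reads
  \[
    \dim\MM\leq\frac{(d+6)(d+9)}{2}-8-\sum\frac{n_{i}(n_{i}+3)}{2}-\frac{\ell}{3}.
  \]
  Subtracting $\frac{7}{2}K^{2}+28=\frac{7}{4}(d^{2}-\sum n_{i}^{2})+28$ gives \eqref{equation:plane}.
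\end{proof}

\begin{corollary}
  \label{corollary:genusTwo}
  Suppose $W$ has a ruling with $N\cdot F=2$.
  Then $\eta\leq 0$, with equality only if $K^{2}=2\chi-6$.
  In particular, this holds if $X$ has a fibration by curves of genus $2$.
\end{corollary}
\begin{proof}
  By Lemma \ref{lemma:models}(1) we may take $\mu=1$ in \eqref{equation:ruled}.
  Thus $\eta\leq 0$, and equality forces $c=\ell=0$.
  In that case $W$ is a Hirzebruch surface, so $C$ is empty or a section.
  As $B\cdot F=6$ and $(B+C)\cdot F$ is even, $C$ is empty.
  By \eqref{equation:degree} we have $-K_{W}\cdot N=K^{2}+4$, and the formula for a double cover gives
  \[
    \chi=2+\frac{B\cdot N}{8}=2+\frac{N^{2}-2K_{W}\cdot N}{8}=\frac{K^{2}}{2}+3.
  \]
  For the last claim, the hyperelliptic involution of the fibers is biregular because $X$ is minimal.
  The induced ruling of $W$ has $N\cdot F=2$.
\end{proof}

\begin{corollary}
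  \label{corollary:degreeTwo}
  Suppose the canonical map of $X$ is generically finite of degree $2$, and let $b$ be as in Definition \ref{definition:canonicalSystem}.
  Assume either $b\leq 4p_{g}-12$, or $p_{g}=3$ and $K^{2}\leq 5$.
  If $\eta\geq 0$ then $K^{2}=2\chi-6$.
  If $\eta>0$ then $X$ is a double plane branched along a smooth curve of degree $8$ or $10$.
\end{corollary}
\begin{proof}
  Let $\iota$ be the covering involution, so $W$ is birational to the canonical image, a surface of degree $b/2$ in $\PP^{p_{g}-1}$.
  Let $\Gamma'$ be the pullback of a general hyperplane section to a blow-up $W'\to W$ resolving this map, and let $\Gamma$ be its image in $W$.
  Then $\Gamma$ is nef and $N\cdot\Gamma=\tau^{*}K\cdot\pi^{*}\Gamma=a\leq K^{2}$.

  The line bundle $\OO_{\Gamma'}(\Gamma')$ has degree $b/2$ and at least $p_{g}-1$ sections.
  Under either assumption $b<4p_{g}-8$; note $b=2$ if $p_{g}=3$.
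  By Clifford's theorem the line bundle is nonspecial, so $\Gamma'$ has genus at most $b/2-p_{g}+2$.
  Therefore
  \[
    -K_{W}\cdot\Gamma\geq-K_{W'}\cdot\Gamma'\geq 2p_{g}-2-\tfrac{1}{2}b.
  \]
  The right side is at least $4$ under the first assumption and equals $3$ under the second.
  Lemma \ref{lemma:models}(2) gives a model with $N_{0}+\mu K_{0}$ nef and
  \begin{equation}
    \label{equation:index}
    4\mu\leq K^{2}\qquad\text{or}\qquad 3\mu\leq K^{2}\leq 5\text{ and }c=0.
  \end{equation}

  \emph{Suppose the model is ruled.}
  Then $2\mu=N\cdot F$ is an integer.
  If $\mu=\frac{1}{2}$ then the nef divisor $\tau_{*}\pi^{*}F$ has degree $1$ against $K$, so its self-intersection is odd and positive.
  The Hodge index theorem gives $K^{2}=1$, contradicting $K^{2}\geq b\geq 2$.
  If $\mu=1$ then Corollary \ref{corollary:genusTwo} applies.

  Let $\mu\geq\frac{3}{2}$.
  We claim $\eta<0$.
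  This is immediate from \eqref{equation:ruled} and \eqref{equation:index} if $c\geq 1$ or $K^{2}>4\mu$.
  Otherwise $c=0$ and $K^{2}\leq 4\mu$.
  Since $N_{0}\equiv-\mu K_{0}+tF$ with $t\geq 0$, we have
  \[
    \sum n_{i}^{2}=N_{0}^{2}-2K^{2}\geq 8\mu^{2}-2K^{2}>0.
  \]
  This proves the claim when $K^{2}=4\mu$.
  If $K^{2}<4\mu$ then \eqref{equation:index} forces $\mu=\frac{3}{2}$ and $K^{2}=5$.
  Then $\sum n_{i}=\sum n_{i}^{2}\geq 8$, and \eqref{equation:ruled} gives $\eta\leq\frac{5}{6}-2$.

  \emph{Suppose the model is a plane model.}
  Here $d=3\mu$ and $\sum n_{i}^{2}=d^{2}-2K^{2}$, so $d\geq 2$.
  If $d\geq 6$ then \eqref{equation:index} gives $\sum n_{i}^{2}\leq d^{2}-\frac{8}{3}d$.
  From $n_{i}\leq d/3$ we get $\sum n_{i}\geq\frac{3}{d}\sum n_{i}^{2}$ and $\ell\geq\frac{9}{d^{2}}\sum n_{i}^{2}$.
  Hence \eqref{equation:plane} yields
  \[
    \eta\leq\frac{9}{4}-\frac{5}{4}(d-3)^{2}+\left(\frac{5}{4}-\frac{9}{2d}-\frac{3}{d^{2}}\right)\left(d^{2}-\frac{8d}{3}\right)=\frac{8}{d}-\frac{d}{3}<0.
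  \]

  If $d\leq 5$ then each $n_{i}$ is $0$ or $1$.
  The number $s$ of indices with $n_{i}=1$ has the same parity as $d$, and
  \[
    \eta\leq\frac{9}{4}-\frac{5}{4}(d-3)^{2}-\frac{s}{4}-\frac{\ell}{3}.
  \]
  This is negative if $d=5$, or if $d\in\{2,4\}$ and $s\geq 2$.
  If $d=3$ then some $n_{i}$ equals $1$.
  As $N$ is nef, the first blow-up over the point $\psi(e_{i})$ also has coefficient $1$.
  The lines through that point give a ruling with $N\cdot F=2$, and Corollary \ref{corollary:genusTwo} applies.

  There remains the case $d\in\{2,4\}$ and $s=0$.
  Then $N=\psi^{*}N_{0}$, so $\psi$ contracts $C$, and $\widetilde{X}$ resolves the double plane $Y$ branched along $B_{0}$.
  The pullback of $K_{Y}$ is numerically $\tau^{*}K$, so $Y$ has canonical singularities.
  Hence $(K^{2},\chi)$ is $(2,4)$ or $(8,7)$.
  In particular $\eta$ is an integer, and $\eta\leq 1-\ell/3$.
  If $\eta>0$ then $\ell=0$, so $B_{0}$ is smooth and $X=Y$.
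\end{proof}

\section{Dimension of the Moduli Space}
We first recall Castelnuovo's inequality in the form we need, which concerns the moving part of $|K|$.
The argument is classical; compare \cite{Bea79}.

\begin{lemma}
  \label{lemma:castelnuovo}
  Suppose the canonical map is birational.
  In the notation of Definition \ref{definition:canonicalSystem} we have $b\geq 3p_{g}-7$, and equality implies $u=0$.
\end{lemma}
\begin{proof}
  A general $D$ maps birationally onto a nondegenerate curve of degree $b$ in $\PP^{r}$, where $r=p_{g}-2\geq 2$.
  By \eqref{equation:canonicalSystem} and Castelnuovo's bound on the genus,
  \[
    b+1+\frac{u+\varepsilon}{2}\leq\sum_{j\geq 1}\max\{0,\ b-1-j(r-1)\}.
  \]
  The right side is at most $b-1$ if $b\leq 3r-2$, and it equals $b+1$ if $b=3r-1$.
\end{proof}

\begin{theorem}
  \label{theorem:main}
  Every irreducible component $\MM$ has $\eta\leq 0$, except the two components of double planes branched along curves of degree $8$ and $10$, which have $\eta=1$.
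  If $\eta=0$ then $K^{2}=2\chi-6$.
\end{theorem}
\begin{proof}
  Let $X$ be a very general member of $\MM$.
  We show that either $\eta<0$ or one of Corollaries \ref{corollary:genusTwo} and \ref{corollary:degreeTwo} applies.

  If $\chi\leq 2$ then \eqref{equation:excess} and Proposition \ref{proposition:oneForms}(1) give $\eta\leq 11\chi-27-\frac{5}{2}K^{2}<0$.
  So assume $\chi\geq 3$, and hence $p_{g}\geq 2$.
  By Theorem \ref{theorem:quoted}(3) and Proposition \ref{proposition:oneForms}(2) we have $\eta\leq 10\chi-26-\frac{5}{2}K^{2}$.
  This is negative when $K^{2}\geq 4\chi-10$, so we may assume
  \begin{equation}
    \label{equation:range}
    K^{2}\leq 4\chi-11=4p_{g}-7-4q.
  \end{equation}
  If $p_{g}=2$ then $K^{2}=1$ and $\dim\MM=28$ by \cite{Hor76b}, so $\eta<0$.
  From now on $p_{g}\geq 3$.

  \emph{Case 1: $|K|$ is composed with a pencil.}
  Write $K\equiv nF+Z$, where $F$ is a general irreducible curve of the pencil, $Z$ is the fixed part, and $n\geq p_{g}-1\geq 2$.
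  Since $K^{2}\geq nK\cdot F$, the inequality \eqref{equation:range} gives $K\cdot F\leq 3$.
  If $F^{2}=0$ then $K\cdot F=2$, so $X$ has a genus $2$ fibration and Corollary \ref{corollary:genusTwo} applies.

  Suppose $F^{2}>0$.
  From $K\cdot F\geq nF^{2}$ and the parity of $K\cdot F+F^{2}$ we get $F^{2}=1$, $K\cdot F=3$, and $n\leq 3$.
  Then $3n\leq K^{2}\leq 4n-3-4q$ and \eqref{equation:range} force $n=3$, $K^{2}=9$, $q=0$, and $p_{g}=4$.
  By the Hodge index theorem $Z=0$, so $K$ is linearly equivalent to $3F$.
  The curve $F$ is smooth of genus $3$, and $\OO_{F}(F)$ has degree $1$.
  The conormal sequence gives
  \[
    h^{0}(\Omega_{X}(3F))\leq\sum_{j=1}^{3}\Big(h^{0}(\OO_{F}((j-1)F))+h^{0}(K_{F}+jF|_{F})\Big)\leq 6+12,
  \]
  and $\eta<0$ by \eqref{equation:excess}.

  \emph{Case 2: the canonical map is generically finite, of degree $\nu$.}
  We use Definition \ref{definition:canonicalSystem}.
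  If $\nu\geq 3$ then $b\geq\nu(p_{g}-2)\geq 3p_{g}-6$.
  If $\nu=2$ then $b$ is even, and by \eqref{equation:range} Corollary \ref{corollary:degreeTwo} applies unless $p_{g}\geq 4$ and $b\geq 4p_{g}-10\geq 3p_{g}-6$.
  In view of Lemma \ref{lemma:castelnuovo}, we may thus assume
  \begin{equation}
    \label{equation:movingPart}
    b\geq 3p_{g}-6,\qquad\text{or}\qquad b=3p_{g}-7,\ \nu=1,\text{ and }u=0.
  \end{equation}

  Suppose $u\geq 1$ and $a=K^{2}$.
  Then $K^{2}=b+u$, and Proposition \ref{proposition:baseLocus}(1) with \eqref{equation:excess} gives
  \[
    \eta\leq 10p_{g}-4b-\tfrac{7}{2}u-16\leq\tfrac{9}{2}-2p_{g}<0.
  \]

  Suppose $u\geq 1$ and $a<K^{2}$.
  By \eqref{equation:range} and \eqref{equation:movingPart} we have $16b>9K^{2}$, so $a>\frac{3}{4}K^{2}$ by \eqref{equation:canonicalSystem}.
  Since $K^{2}\geq b+u+1$, Proposition \ref{proposition:baseLocus}(2) gives
  \[
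    \eta\leq 10p_{g}-\tfrac{7}{2}b-u-\tfrac{39}{2}\leq\tfrac{1}{2}(1-p_{g})<0.
  \]

  Finally, suppose $u=0$.
  Then $|K|$ is base point free and $b=K^{2}$.
  Proposition \ref{proposition:oneForms}(3) gives
  \[
    \eta\leq\max\left\{11p_{g}-\tfrac{9}{2}K^{2}-18,\ 10p_{g}-4K^{2}-17\right\}.
  \]
  This is negative if $p_{g}\geq 6$ and $K^{2}\geq 3p_{g}-7$, if $p_{g}\geq 4$ and $K^{2}\geq 3p_{g}-6$, and if $p_{g}=3$ and $K^{2}\geq 4$.
  By \eqref{equation:movingPart}, three triples $(p_{g},K^{2},\nu)$ remain.
  We count their parameters directly; the groups below act with finite stabilizers because $X$ is of general type.
  \begin{itemize}
    \item $(3,3,3)$.
    Here $q=0$ and $h^{0}(2K)=7$, so some $y\in H^{0}(2K)$ is not in the polynomial ring $\operatorname{Sym}H^{0}(K)$.
    The canonical ring is finite of rank $3$ over this normal ring.
    After translating $y$, it follows that $X$ is birational to a surface $y^{3}+f_{4}y+f_{6}=0$, where $f_{i}$ is a ternary form of degree $i$.
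    Thus $\dim\MM\leq 15+28-\dim\operatorname{GL}_{3}=34$.
    \item $(4,5,1)$.
    Here $X$ is birational to a quintic in $\PP^{3}$, so $\dim\MM\leq 55-\dim\operatorname{PGL}_{4}=40$.
    \item $(5,8,1)$.
    Since $h^{0}(2K)\leq 14$, the canonical image lies on an irreducible quadric $Q\subset\PP^{4}$.
    Since $h^{0}(4K)\leq 54<55=h^{0}(\OO_{Q}(4))$, it also lies on a quartic not containing $Q$.
    It has degree $8$, so it is the complete intersection.
    Thus $\dim\MM\leq 14+54-\dim\operatorname{PGL}_{5}=44$.
  \end{itemize}
  In all three cases $\eta<0$.

  We have shown that $\eta\geq 0$ implies $K^{2}=2\chi-6$, and that $\eta>0$ implies $X$ is a double plane branched along a smooth curve of degree $8$ or $10$.
  The canonical map of such a surface recovers the double cover.
  These double planes therefore form irreducible families of dimensions $44-8=36$ and $65-8=57$, with $K^{2}=2$ and $K^{2}=8$.
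  A component containing either family has $\eta\geq 1$, so it is the closure of that family and $\eta=1$.
\end{proof}

\begin{remark}
  \label{remark:sharp}
  We recall the families of \cite{Hor76a} that show Theorem \ref{theorem:main} is sharp.
  Let $\beta\geq 6$ be an integer and choose $e\in\{0,1\}$ of the same parity.
  On the Hirzebruch surface $\mathbb{F}_{e}$, with fiber $F$ and a section $\Delta$ satisfying $\Delta^{2}=-e$, take a smooth curve $B\in|6\Delta+(\beta+3e)F|$.
  The divisor $K_{\mathbb{F}_{e}}+\frac{1}{2}B$ is very ample with square $\beta-4$.
  Hence the double cover branched along $B$ is minimal of general type with $K^{2}=2\beta-8$, and its canonical map recovers the pair $(\mathbb{F}_{e},B)$.
  These surfaces depend on
  \[
    \dim|B|-\dim\operatorname{Aut}(\mathbb{F}_{e})=(7\beta+6)-6=\tfrac{7}{2}K^{2}+28
  \]
  moduli, and every even $K^{2}\geq 4$ occurs.
\end{remark}

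We close with what the argument leaves open.
For odd $K^{2}$ we have not determined the exact maximum.
Also, Section 4 bounds the dimension of an actual family, so we do not claim the bound of Theorem \ref{theorem:main} for $h^{1}(T_{X})$.

Finally, on the Noether line the number $\frac{7}{2}K^{2}+29$ equals $7\chi+8$.
Does every component satisfy $\dim\MM\leq 7\chi+8$?
By Noether's inequality this would be a stronger statement than $\dim\MM\leq\frac{7}{2}K^{2}+29$.
The last part of Proposition \ref{mainproposition} confirms it for regular surfaces with base point free canonical system and $K^{2}\geq 6\chi$.

\end{document}
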